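\documentclass[a4paper,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{a4wide,amsmath,amssymb,hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\s}{\mathbb S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\ul}{\underline}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\CEmb}{C\mathrm{Emb}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\cro}{\mathrm{cr}}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\tfib}{tfib}
\DeclareMathOperator*{\holim}{holim}
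\DeclareMathOperator*{\hocolim}{hocolim}

\title{Convergence of the Weiss--Williams tower for spaces of embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P\subset M^d$ be a submanifold of handle dimension $p\le d-3$. Mu\~noz-Ech\'aniz approximated the difference between block and ordinary embeddings of $P$ into $M$ by an infinite loop space, through a $(2d-p-5)$-connected map. This is the first stage of a tower coming from orthogonal calculus. For $d\ge5$ we prove that the map to the $n$-th stage is $((n+1)(d-3)+1-p)$-connected. The tower therefore converges, and describes the difference integrally and in all degrees. We also show that this connectivity is optimal for every $n$, $d$ and $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a compact smooth $d$-manifold and $P\subset M$ a compact submanifold transverse to $\partial M$, of handle dimension $p$ relative to $\partial_0P=P\cap\partial M$. The surgery-pseudoisotopy program studies the embeddings of $P$ into $M$ by comparing them with block embeddings, in a fibre sequence
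\[
\Emb^{(\sim)}_{\partial_0}(P,M)\longrightarrow \Emb_{\partial_0}(P,M)\longrightarrow\widetilde{\Emb}_{\partial_0}(P,M).
\]
For $p\le d-3$, surgery theory gives access to the base in all degrees \cite{GKW}. Pseudoisotopy theory has described the fibre only in a range. It is $(d-p-3)$-connected by Morlet's disjunction lemma \cite{BLR}, and the next approximation is the following analogue of a theorem of Weiss and Williams \cite{WW}.

\begin{thm}[Mu\~noz-Ech\'aniz {\cite[Theorem A]{ME}}, with the range of \cite{GKK}]\label{thm:ME}
If $d\ge4$ and $p\le d-3$, there is a $(2d-p-5)$-connected map
\[
\Phi^{\Emb}:\Emb^{(\sim)}_{\partial_0}(P,M)\longrightarrow\Omega^\infty\big(\mathbf{CE}(P,M)_{hC_2}\big),
\]
where $\mathbf{CE}(P,M)$ is the concordance embedding spectrum.
\end{thm}

The purpose of this paper is to remove the restriction on the degrees.

\subsection{The Weiss--Williams tower}
Thickening $P$ does not change $\Emb^{(\sim)}_{\partial_0}(P,M)$ \cite[Proposition 3.3]{ME}. We therefore take all submanifolds to have codimension zero, and write $M-P$ for the closed complement. For an inner product space $V$, put
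\[
B_M(V)=B\Diff^b_\partial(M\times V),\qquad F(V)=\fib\big(B_{M-P}(V)\to B_M(V)\big),
\]
where $\Diff^b$ denotes diffeomorphisms that are bounded in the $V$-direction. Orthogonal calculus \cite{Wei95} attaches to $F$ a Taylor tower $T_nF$ and derivative spectra $\Theta F^{(n)}$ with $O(n)$-action. Set
\[
\cW_n=\fib\big(T_nF(0)\to T_0F(0)\big),\qquad\text{so that}\qquad \fib(\cW_n\to\cW_{n-1})\simeq\Omega^\infty\big(\Theta F^{(n)}_{hO(n)}\big).
\]
For $d\ge5$ and $p\le d-3$, the fibre of $F(0)\to T_0F(0)$ is $\Emb^{(\sim)}_{\partial_0}(P,M)$ by \cite[Proposition 3.13]{ME}. This gives compatible maps
\[
\Phi_n:\Emb^{(\sim)}_{\partial_0}(P,M)\longrightarrow\cW_n .
\]
Here $\cW_0$ is contractible, $\Theta F^{(1)}=\mathbf{CE}(P,M)$, and $\Phi_1$ is the map $\Phi^{\Emb}$ \cite[Definition 3.14]{ME}.

\begin{thmx}\label{A}
Let $d\ge5$ and $p\le d-3$. For every $n\ge0$, the map $\Phi_n$ is
\[
\big((n+1)(d-3)+1-p\big)\text{-connected},
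\]
and for $n\ge1$ the spectrum $\Theta F^{(n)}$ is $(n(d-3)-p)$-connected. In particular,
\[
\Emb^{(\sim)}_{\partial_0}(P,M)\simeq\holim_n\cW_n .
\]
\end{thmx}

The cases $n=0$ and $n=1$ are Morlet's lemma and Theorem \ref{thm:ME}. The next stages are $(3d-p-8)$-connected, $(4d-p-11)$-connected, and so on. One obtains a spectral sequence
\[
E^1_{n,t}=\pi_t\big(\Theta F^{(n)}_{hO(n)}\big)\ \Longrightarrow\ \pi_t\,\Emb^{(\sim)}_{\partial_0}(P,M)\qquad(n\ge1)
\]
with finitely many non-zero terms for each $t$. For long knots, the computation of \cite[Proposition 6.2]{ME} describes its first column away from $2$.

\begin{rem}[Diffeomorphism groups]
Let $\rho(M)$ be the fibre of $B_M(0)\to\holim_nT_nB_M(0)$, which measures the failure of convergence for $B\Diff_\partial(M)$. By Theorem \ref{A}, the map $\rho(M-P)\to\rho(M)$ has contractible fibre. So for $d\ge5$, the space $\Omega\rho(M)$ is unchanged by attaching handles of index at least $3$.
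\end{rem}

\subsection{Higher stability for concordance embeddings}
Theorem \ref{A} follows from an estimate for the unstable derivatives $F^{(n)}$, which we prove in multirelative form. For disjoint submanifolds $P_1,\dots,P_r\subset M$ with $r\ge1$, define an orthogonal functor as the total homotopy fibre
\[
F(P_1,\dots,P_r;M)=\tfib_{S\subset\{1,\dots,r\}}B_{M-\bigcup_{i\notin S}P_i}.
\]
Thus $F(P;M)=F$.

\begin{thmx}\label{B}
Let $d\ge5$, and let $P_i$ have handle dimension $p_i\le d-3$ for all $i$. For $n\ge1$ and $\dim V=v$, the space $F(P_1,\dots,P_r;M)^{(n)}(V)$ is $c$-connected, where
\begin{equation}\label{eq:c}
c=n(d+v-3)+2-d+\sum_{i=1}^r(d-p_i-2).
\end{equation}
\end{thmx}

The case $n=1$ corresponds to Goodwillie's multiple disjunction lemma for concordance embeddings \cite{Goo90}. The case $n=2$ corresponds to the multirelative stability theorem of Goodwillie--Krannich--Kupers \cite[Section 2.3]{GKK}. We use the first of these results, and a special case of the second. To our knowledge the cases $n\ge3$ are new.

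\subsection{Optimality}
None of the bounds in Theorem \ref{A} can be raised.

\begin{thmx}\label{C}
Let $d\ge5$ and $0\le p\le d-3$. Let $M=S^1\times D^{d-1}$, and let $P$ be a tubular neighbourhood of a neatly embedded $p$-disc. Then for every $n\ge0$ the map $\Phi_n$ is not $\big((n+1)(d-3)+2-p\big)$-connected.
\end{thmx}

For $n=1$, this and \cite[Theorem A]{ME} show that the concordance embedding stable range is exactly $2d-p-5$ for all such $d$ and $p$. Its sharpness is discussed in \cite[Remark 6.6]{ME}.

\begin{rem}[The hypotheses]
The assumption $p\le d-3$ is needed already for the stability of concordance embeddings: Lobo Fernandes and Mu\~noz-Ech\'aniz show that the bound $2d-p-5$ fails for $p=d-2$ \cite[Section 1.2]{LM}. Unlike Theorem \ref{thm:ME}, our results do not cover $d=4$. The obstacle is the passage to low degrees in Lemma \ref{lem:points}, and we do not know whether the tower converges in that dimension.
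\end{rem}

\subsection{Method and earlier work}
The proof runs embedding calculus in the direction of $V$, simultaneously for all subspaces that enter the $n$-th derivative. The filtration in Section \ref{sec:filt} is a sheaf-theoretic variant of Weiss' description of the layers of embedding calculus \cite{Wei99}, and its convergence is proved by the induction of Goodwillie--Weiss \cite{GW}. Applying orthogonal calculus in the target alone, which we do as an auxiliary step, is due to Arone \cite{Aro09}. So is the use of Miller's filtration in orthogonal calculus \cite{Aro02}. The handle-splitting argument comes from \cite{BLR,GK,GKK}.

The expectation that the order of a derivative matches the loop order in a graph complex appears in \cite{RW} and \cite[Remark 6.6]{ME}. Rational information on second derivatives of related functors can be found in \cite{KRW,LM}. We estimate the higher derivatives, but do not identify them.

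\subsection*{Structure of the paper}
Section \ref{sec:prelim} collects the results that we quote. Section \ref{sec:filt} constructs a filtration of presheaves. Section \ref{sec:points} contains the main estimate, for unions of $0$-handles and after looping. Theorems \ref{A} and \ref{B} are deduced in Section \ref{sec:proof}, and Theorem \ref{C} is proved in Section \ref{sec:opt}.

\subsection*{Conventions}
Fibres and total fibres are homotopy fibres over basepoints. A spectrum is $b$-connective if it is $(b-1)$-connected. We write $\ul k=\{1,\dots,k\}$ and $v=\dim V$. A pointed space is \emph{built from} a list of spaces if it is the top of a finite tower over a point whose successive fibres belong to the list. Corners are smoothed without comment.

\section{Preliminaries on orthogonal calculus and disjunction}\label{sec:prelim}

\subsection{Derivatives as total fibres}
An orthogonal functor $X$ is a continuous functor from finite-dimensional real inner product spaces to pointed spaces or spectra. We use the following facts from \cite[Proposition 2.2, Proposition 5.3, Example 5.7, Theorem 9.1]{Wei95}.
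\begin{itemize}
\item[(O1)] There are fibre sequences $X^{(n+1)}(V)\to X^{(n)}(V)\to\Omega^nX^{(n)}(V\oplus\R)$, with $X^{(0)}=X$. The $nv$-th space of $\Theta X^{(n)}$ is $X^{(n)}(\R^v)$.
\item[(O2)] The space $X^{(n)}(V)$ is the fibre of $X(V)\to\tau_{n-1}X(V)=\holim_{0\ne U\subset\R^n}X(V\oplus U)$, where the limit is over the topological poset of subspaces. One has $T_nX=\hocolim_j\tau_n^jX$, and the fibre of $T_nX\to T_{n-1}X$ is $V\mapsto\Omega^\infty\big((S^{nV}\wedge\Theta X^{(n)})_{hO(n)}\big)$.
\item[(O3)] For a spectrum $\Theta$ with $O(j)$-action, the $n$-th derivative of $V\mapsto(S^{jV}\wedge\Theta)_{hO(j)}$ is $(S^{jV}\wedge\Theta)_{hO(j-n)}$ if $n\le j$, and is trivial if $n>j$. In particular, the $n$-th derivative of $V\mapsto\s^{jV}$ is $jv$-connective, and it vanishes if $j<n$.
\end{itemize}

Fix $n\ge1$ and $V$, and put
\[
E=V\oplus\R^n,\qquad e=\dim E=v+n.
\]
For $I\subset\ul n$, let $Q_I$ be the manifold of flags in $\R^n$ whose set of dimensions is $I$. Let $U_I\subset Q_I\times E$ be the vector bundle whose fibre is the sum of $V$ and the largest member of the flag, with $U_\emptyset=V$. For $I\subset I'$, the bundle $U_I$ pulls back to a subbundle of $U_{I'}$ along $Q_{I'}\to Q_I$.

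We drop $I$ from the notation, call a construction \emph{natural in $(Q,U)$} if it is compatible with these maps, and write $\nabla$ for the total fibre over $I\subset\ul n$. Sorting the chains of subspaces in (O2) by their dimensions gives
\begin{equation}\label{eq:nabla}
X^{(n)}(V)\simeq\nabla\,\Gamma(Q;X(U)).
\end{equation}
If $\max I=u$, then $\dim Q_I+|I|-1\le u(n-u)+\binom u2+u-1\le nu-1$. Choosing cell structures on the $Q_I$, we see that
\begin{equation}\label{eq:built}
\tau_{n-1}X(V)\text{ is built from spaces }\Omega^sX(V\oplus\R^u)\text{ with }1\le u\le n,\ 0\le s\le nu-1.
\end{equation}

\begin{lem}[cf.\ {\cite{Wei98}}]\label{lem:weiss}
Let $b$ be an integer.
\begin{itemize}
\item[(i)] If $X(V)$ is $(nv+b)$-connected for all $V$, then so is $X^{(n)}(V)$, and $T_{n-1}X\simeq*$.
\item[(ii)] If $X^{(n)}(V)$ is $(nv+b)$-connected for all $V$, then so is the fibre of $X(V)\to T_{n-1}X(V)$.
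\end{itemize}
\end{lem}

\begin{proof}
In the situation of (i), the space $\tau_{n-1}X(V)$ is $(nv+b+1)$-connected by \eqref{eq:built}. Both claims follow, the second by iteration. For (ii), the fibre of $\tau^j_{n-1}X\to\tau^{j+1}_{n-1}X$ is $\tau_{n-1}^j(X^{(n)})$, which is $(nv+b+j)$-connected by the same argument.
\end{proof}

\subsection{The orthogonal groups}
We write $\mathsf P_m$ for the Goodwillie tower of the identity \cite{Goo03,Joh}. If $Z$ is $b$-connected and $b\ge1$, the fibre of $Z\to\mathsf P_mZ$ is $(m+1)b$-connected. The $m$-th layer is $\Omega^\infty\big((\partial_m\wedge Z^{\wedge m})_{h\Sigma_m}\big)$, where $\partial_m$ is a finite wedge of copies of $\s^{1-m}$.

\begin{lem}\label{lem:O}
For $d\ge2$ and $n\ge1$, the $n$-th derivative of $O(\R^d\oplus-)$ at $V$ is $(n(d+v-1)-1)$-connected.
\end{lem}

\begin{proof}
Let $St(V)$ be the Stiefel manifold of isometries $\R^N\to\R^N\oplus\R^d\oplus V$, based at the inclusion $\iota$. There is a natural fibre sequence
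\[
O(\R^d\oplus V)\longrightarrow O(\R^N\oplus\R^d\oplus V)\longrightarrow St(V).
\]
The connectivity of the $n$-th derivative of the middle term tends to infinity with $N$. It therefore suffices to show that $St^{(n)}(V)$ is $n(d+v-1)$-connected.

Filter $St(V)$ by the rank of $\phi-\iota$. Naturally in $V$, the $j$-th quotient is the Thom space of $\mathfrak{so}(\gamma)\oplus\mathrm{Hom}(\gamma,\R^d\oplus V)$ over the Grassmannian of $j$-planes $\gamma\subset\R^N$ \cite{Mil,Cra}. So $\Sigma^\infty St^{\wedge m}$ is a finite extension of functors $\Sigma^a\s^{jV}$ with $j\ge m$ and $a\ge jd$. By (O3), its $n$-th derivative is $\max(m,n)(d+v)$-connective.

The $n$-th derivative of the $m$-th layer of $\mathsf P_\bullet St$ thus has no homotopy below degree
\[
\max(m,n)(d+v)+1-m\ \ge\ n(d+v-1)+1.
\]
As $St(V)$ is simply connected, the claim follows on letting $m\to\infty$.
\end{proof}

\subsection{Bounded diffeomorphisms and disjunction}
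Write $\CEmb(P,M)$ for the space of concordance embeddings. We quote five results. Both equivalences below are natural for codimension zero inclusions of the ambient manifold.
\begin{itemize}
\item[(B1)] Conjugation by translations gives an equivalence
\[
\Diff^b_\partial(M\times D^1\times V)\longrightarrow\Omega\Diff^b_\partial(M\times\R\times V),
\]
natural in $V$ \cite[Proposition 1.5]{WW}.
\item[(B2)] If $d\ge5$ and $p\le d-3$, then $F(P;M)^{(1)}(V)$ is $v$-connected. There is an equivalence
\[
\Omega^{v+1}F(P;M)^{(1)}(V)\simeq\Omega\CEmb(P\times D^v,M\times D^v),
\]
under which the second map in (O1) corresponds, up to homotopy, to stabilisation \cite[Proposition 3.11, Lemma 3.12]{ME}.
\item[(D1)] If all $p_i\le d-3$, then the $(r-1)$-cube formed by the spaces $\CEmb(P_1,M-\bigcup_{i\in S}P_i)$, for $S\subset\{2,\dots,r\}$, is $\sum_{i=1}^r(d-p_i-2)$-cartesian. This is \cite[Theorem D]{Goo90}, in the form of \cite[Section 2.5]{GKK}.
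\item[(D2)] If $p\le d-3$, then the stabilisation map $\CEmb(P,M)\to\CEmb(P\times D^1,M\times D^1)$ is $(2d-p-5)$-connected \cite[Theorem A]{GKK}.
\item[(D3)] If $r\ge2$ and all $p_i\le d-3$, then the $r$-cube $S\mapsto\Emb_{\partial_0}(\bigcup_{i\notin S}P_i,M)$ is $\big(3-d+\sum_i(d-p_i-2)\big)$-cartesian \cite[Theorem B]{GK}.
\end{itemize}

\section{Filtering a presheaf by configurations}\label{sec:filt}

\subsection{Sheaves}
Our sheaves take values in the $\infty$-category of spaces, pointed spaces or spectra. They live on locally compact, separable, metrisable spaces of finite dimension. We use the following standard facts \cite[Sections 7.2 and 7.3]{Lur}.

Equivalences are detected on stalks, and proper base change holds. A sheaf on a compact space is the same as a contravariant functor on compact subsets which sends $\emptyset$ to a point, binary unions to pullbacks, and filtered intersections to colimits. The functor $\Gamma_c(Y;-)$ preserves finite limits and filtered colimits, and hence all colimits of sheaves of spectra. If all stalks of $\cG$ are $b$-connected, then $\Gamma_c(Y;\cG)$ is $(b-\dim Y)$-connected.

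Suppose that $Z\to Y$ is an open subset of a fibre bundle whose fibre is an absolute neighbourhood retract. We write $\ul Z$ for the sheaf associated with its spaces of continuous sections. The stalk at $y$ is the fibre $Z_y$, because an extension problem for compact families of sections that is solved at $y$ can be solved near $y$.

\subsection{The filtration}
A \emph{continuous presheaf} on a compact space $N$ is a contravariant functor $\cF$ from compact subsets to pointed spaces which has $\cF(\emptyset)\simeq*$ and sends filtered intersections to colimits.

For a compact subset $C$ of $\Sym^kN=N^k/\Sigma_k$, let $|C|\subset N$ be the union of the supports of its points. Let $\cF^{[k]}$ be the sheafification of $O\mapsto\lim_{C\subset O}\cF(|C|)$. Its stalk at $x$ is $\cF(|x|)$, and there is a natural map $\cF(K)\to\Gamma(\Sym^kK;\cF^{[k]})$. Define continuous presheaves by $R_0\cF=\cF$ and
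\[
L_k\cF(K)=\Gamma\big(\Sym^kK;(R_{k-1}\cF)^{[k]}\big),\qquad R_k\cF=\fib(R_{k-1}\cF\to L_k\cF).
\]

In the same way, for $S\subset\ul k$, the rule $C\mapsto\cF(\bigcup_{i\in S}\mathrm{pr}_iC)$ defines a sheaf $\cF^S$ on the ordered configuration space $\Conf_k(N)$. The sheaf $\cro_k\cF=\tfib_S\cF^S$ is $\Sigma_k$-equivariant, so it descends to $\Conf_k(N)/\Sigma_k$.

\begin{lem}\label{lem:filt}
\leavevmode
\begin{itemize}
\item[(i)] The functors $R_k$ and $L_k$ preserve finite limits and filtered colimits.
\item[(ii)] If $O_1,\dots,O_s$ are disjoint open sets and $s>k$, then the cube $S\mapsto L_k\cF(K\setminus\bigcup_{i\in S}O_i)$ is cartesian.
\item[(iii)] If $K$ has at most $k$ points, then $R_k\cF(K)\simeq*$.
\item[(iv)] There is a natural equivalence $L_k\cF(K)\simeq\Gamma_c(\Conf_k(K)/\Sigma_k;\cro_k\cF)$.
\end{itemize}
\end{lem}

\begin{proof}
The functor $\cF\mapsto\cF^{[k]}$ preserves finite limits and filtered colimits, as one checks on stalks. This gives (i). For (ii), any $k$ points miss one of the $O_i$. So the closed sets $\Sym^k(K\setminus O_i)$ cover $\Sym^kK$, and the cube is the descent cube of this cover.

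We prove (iii) and (iv) by induction. By (iii) for $k-1$, the sheaf $(R_{k-1}\cF)^{[k]}$ has contractible stalks outside the open subset $\Conf_k(N)/\Sigma_k$. Hence $L_k\cF(K)$ is its space of compactly supported sections on $\Conf_k(K)/\Sigma_k$. If $K$ has at most $k$ points, it follows that $R_{k-1}\cF(K)\to L_k\cF(K)$ is an equivalence, which is (iii). Finally, the equivariant maps
\[
(R_{k-1}\cF)^{\ul k}\longleftarrow\cro_kR_{k-1}\cF\longrightarrow\cro_k\cF
\]
are equivalences on stalks, the first by (iii) for $k-1$ and the second by (ii). This proves (iv).
\end{proof}

\begin{lem}\label{lem:inv}
Let $h_t$ be a strong deformation retraction of $K$ onto $K'$, with $h_t$ injective for $t<1$. Suppose that each $\cro_j\cF$ is constant along every path $t\mapsto h_t(x)$, for $0\le t<1$ and $x\in\Conf_j(K)$. If $\cF(K)\to\cF(K')$ is an equivalence, then so is $R_k\cF(K)\to R_k\cF(K')$.
\end{lem}

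\begin{proof}
It suffices to treat each $L_j\cF$. Put $Y=\Sym^jK$, $Y'=\Sym^jK'$ and $\cG=(R_{j-1}\cF)^{[j]}$, and let $h:Y\times[0,1]\to Y$ be the induced deformation. The sheaf $h^*\cG$ is constant on each $\{y\}\times[0,1)$. So its sections over $\{y\}\times[0,1]$ agree with its stalk at $(y,1)$, and by proper base change the middle map in
\[
\Gamma(Y';\cG)\xrightarrow{h_1^*}\Gamma(Y\times\{1\};h^*\cG)\xleftarrow{\ \simeq\ }\Gamma(Y\times[0,1];h^*\cG)\longrightarrow\Gamma(Y\times\{0\};h^*\cG)=\Gamma(Y;\cG)
\]
is an equivalence. The composite is a left inverse to restriction, since a section $s$ extends to $h^*s$. It is a right inverse because $h$ is stationary on $Y'$.
\end{proof}

\section{The derivatives for a finite set of points}\label{sec:points}

Throughout this section $d\ge5$, and $P_1,\dots,P_r$ are disjoint discs in the interior of $M$, with set of centres $A$. The number \eqref{eq:c} is then
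\[
c=n(d+v-3)+(r-1)(d-2).
\]
We keep the notation $E$, $e$, $(Q,U)$ and $\nabla$ of Section \ref{sec:prelim}.

\begin{prop}\label{prop:main}
We have $\pi_i\,F(P_1,\dots,P_r;M)^{(n)}(V)=0$ for $e<i\le c$.
\end{prop}

We will write a looping of this derivative in terms of a presheaf of embeddings, and then estimate the terms of its filtration.

\subsection{Leafwise embeddings}
For $q\in Q$, the \emph{leaves} of $M\times E$ are the subsets $M\times(w+U_q)$. A map is \emph{leafwise} if it sends each leaf into itself.

For a closed subset $C\subset Q\times A\times E$, with slices $C_q$, define a pointed simplicial set $\cE(C)$ as follows. A $j$-simplex is a germ along $\Delta^j\times C$ of a smooth family of leafwise maps $f_{t,q}$, indexed by $(t,q)\in\Delta^j\times Q$, from open subsets of $M\times E$ to $\operatorname{int}M\times E$. We require that $f_{t,q}$ be injective on $C_q$ and a local diffeomorphism at its points, and that the germ be that of the inclusion outside a compact subset of $C$.

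Such a family is a family of embeddings on a neighbourhood of $C$, and it extends by the inclusion to a neighbourhood of infinity. By compactness, $\cE$ therefore sends filtered intersections to colimits. Its restriction maps are Kan fibrations. Indeed, the usual proof of the parametrised isotopy extension theorem applies, since a vector field tangent to the leaves remains so when it is cut off.

Let $N=(A\times E)^+$ be the one-point compactification, and put $N_{A'}=(A'\times E)^+$ for $A'\subset A$. Then
\[
\cE_Q(K)=\cE\big(Q\times(K\setminus\{\infty\})\big)
\]
is a continuous presheaf on $N$, natural in $(Q,U)$. Define
\[
\cG_k=\tfib_{A'\subset A}\nabla\,R_k\cE_Q(N_{A'}),\qquad \Lambda_k=\tfib_{A'\subset A}\nabla\,L_k\cE_Q(N_{A'}).
\]
These spaces fit in fibre sequences $\cG_k\to\cG_{k-1}\to\Lambda_k$.

\begin{lem}\label{lem:alex}
There is an equivalence $\Omega\cG_0\simeq\Omega^{e+1}F(P_1,\dots,P_r;M)^{(n)}(V)$.
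\end{lem}

\begin{proof}
Let $D_M$ be the simplicial group of compactly supported smooth $Q$-families of leafwise diffeomorphisms of $M\times E$ which are the identity near the boundary. Let $D^b_M$ be the analogous space of continuous families of bounded leafwise diffeomorphisms, with the weak topology. As in \cite[Definition 2.4]{ME}, a bound is part of the data; it is a contractible choice, and we suppress it. Consider the maps
\[
D_M\longrightarrow\Omega^ED^b_M\longleftarrow\Omega^E\,\Gamma\big(Q;\Diff^b_\partial(M\times U)\big).
\]
The first sends $\phi$ to the family of its conjugates by translations $w\in E$, which tend to the identity as $w\to\infty$. The second takes the product with the identity of $U^\perp$. Both are natural in $(Q,U)$ and in codimension zero inclusions of $M$.

All three terms are equivalent to section spaces of bundles over $Q$, so we may check at a point of $Q$ that the maps are equivalences. The second is one, by contracting the parameter space $U^\perp$, and restriction to the leaf $M\times U$ is an inverse. After this restriction, the first map is $\Omega^{U^\perp}$ applied to the $\dim U$-fold iterate of (B1).

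Let $P_{A'}$ be the union of the discs with centres in $A'$. By isotopy extension, $D_M\to\cE_Q(N_{A'})$ is a fibration. Its fibre consists of the diffeomorphisms that are the identity near $A'\times E$, so it is equivalent to $D_{M-P_{A'}}$. Hence, naturally in $(Q,U)$ and $A'$,
\[
\Omega^{e+1}\Gamma\big(Q;F(P_{A'};M)(U)\big)\simeq\fib(D_{M-P_{A'}}\to D_M)\simeq\Omega\,\cE_Q(N_{A'}).
\]
The total fibre of $A'\mapsto F(P_{A'};M)$ is $F(P_1,\dots,P_r;M)$. Now apply \eqref{eq:nabla}.
\end{proof}

\subsection{The sheaves on configuration spaces}
Put $Y=\Conf_k(A\times E)$, and write its points as $x=(x_1,\dots,x_k)$ with $x_i=(a_i,w_i)$. For $S\subset\ul k$, let $C_S\to Q\times Y$ have as fibre over $(q,x)$ the space of tuples $(y_i)_{i\in S}$ of distinct points of $\operatorname{int}M\times E$, with $y_i$ in the leaf of $x_i$. Let $J_S\to C_S$ record in addition, for each $i\in S$, an isomorphism $T_{x_i}(M\times E)\to T_{y_i}(M\times E)$ over $E/U_q$. Both are pointed by $y_i=x_i$ and the identity isomorphisms.

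Taking $1$-jets defines maps of sheaves $\cE_Q^S\to\mathrm{pr}_*\ul{J_S}$ on $Y$. They are equivalences on stalks, because the germs with prescribed $1$-jets form a convex set in leafwise exponential coordinates. The sheaf $\cro_k\cE_Q$ is trivial at configurations containing $\infty$. So Lemma \ref{lem:filt}(iv) gives
\begin{equation}\label{eq:layer}
\Lambda_k\simeq\nabla\,\Gamma_c\big(Q\times Y'/\Sigma_k;\ \tfib\nolimits_S\ul{J_S}\big).
\end{equation}
Here $Y'\subset Y$ is the open and closed subset on which every element of $A$ occurs among the $a_i$; passing to it is the effect of the total fibre over $A'$.

\subsection{Convergence of the filtration}

\begin{lem}\label{lem:conv}
The connectivity of $\cG_k$ tends to infinity with $k$.
\end{lem}

\begin{proof}
It suffices to prove this for $R_k\cE_Q(N)$, for each $(Q,U)$ and each finite set $A$. We first reduce to a single leaf.

Let $\mathcal L$ be the one-point compactification of the space of leaves $(Q\times E)/U$. For compact $Z\subset\mathcal L$, let $\cE_Z(K)$ be the value of $\cE$ on the part of $Q\times(K\setminus\{\infty\})$ that lies over $Z$. Germs can be glued, and leafwise maps keep distinct leaves disjoint. So $Z\mapsto\cE_Z$ sends binary unions to strict pullbacks, which are homotopy pullbacks since restrictions are fibrations. It also sends filtered intersections to colimits. By Lemma \ref{lem:filt}(i), the functor $Z\mapsto R_k\cE_Z(N)$ is a sheaf on $\mathcal L$, and its global sections are $R_k\cE_Q(N)$. It is thus enough to bound the connectivity of its stalks.

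The stalk at infinity is trivial. At any other point $z$, restricting germs to the leaf $z$ is an equivalence. By Lemma \ref{lem:filt}(iv), the stalk is then $R_k\Psi((A\times\R^u)^+)$. Here $u=\dim U$, and $\Psi$ is the presheaf defined like $\cE_Q$, with $Q$ a point and $U=E=\R^u$. In this case the $J_S$ are fibre bundles, so the sheaves $\cro_j\Psi$ are locally constant on $\Conf_j(A\times\R^u)$.

Put $D=d+u$ and fix $k\ge1$. We claim that if $K\subset A\times\R^u$ is a finite union of parallel $j$-planes, then $R_k\Psi(K^+)$ is $\gamma_j$-connected, where
\[
\gamma_j=2-D+(k+1)(D-j-2).
\]
Since $\gamma_u=2-D+(k+1)(d-2)$, this will prove the lemma.

For $j=0$, the space $R_k\Psi(K^+)$ is built from the total fibres of the cubes $(R_k\Psi(S))_{S\subset T}$, for $T\subset K^+$. These are trivial if $|T|\le k$, by Lemma \ref{lem:filt}(iii). If $|T|>k$, they agree with the total fibres for $\Psi$, by Lemma \ref{lem:filt}(ii). The latter are trivial if $\infty\in T$, and are $\gamma_0$-connected otherwise, by (D3).

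For $j>0$, choose a linear coordinate that is non-constant on the planes. Choose $k+1$ bounded open intervals with disjoint closures, and let $O_0,\dots,O_k\subset A\times\R^u$ be their preimages. Put $K_S=K^+\setminus\bigcup_{i\in S}O_i$. By Lemma \ref{lem:filt}(ii), the cubes $R_k\Psi(K_S)$ and $\Psi(K_S)$ have the same total fibre. By isotopy extension, this is the total fibre of a cube of embedding spaces of $k+1$ disjoint unions of $j$-handles in a $D$-manifold, up to a colimit over the size of the supports. It is $\gamma_j$-connected by (D3).

For $S\ne\emptyset$, the chosen coordinate ranges on $K_S$ over two rays and some compact intervals. Push the rays to infinity and shrink the intervals to their midpoints. This deforms $K_S$ onto $(K')^+$, for a finite union $K'$ of parallel $(j-1)$-planes. The restriction $\Psi(K_S)\to\Psi((K')^+)$ is an equivalence by the contractibility of spaces of collars. By Lemma \ref{lem:inv} and induction, $R_k\Psi(K_S)$ is $\gamma_{j-1}$-connected. The homotopy limit over $S\neq\emptyset$ therefore has connectivity at least $\gamma_{j-1}-k=\gamma_j+1$, and the claim follows.
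\end{proof}

\subsection{Connectivity of the layers}

\begin{lem}\label{lem:layers}
For every $k\ge1$, the space $\Lambda_k$ is $(c-e)$-connected.
\end{lem}

\begin{proof}
Suppose first that $k=1$. Then $Y'$ is empty unless $A$ is a single point $a$. In that case, let $J(V)$ be the space of pairs of a point $y\in M$ and an isomorphism $T_aM\oplus V\to T_yM\oplus V$. The block diagonal isomorphisms form a deformation retract of those allowed in $J_{\{1\}}$, so \eqref{eq:layer} gives $\Lambda_1\simeq\Omega^eJ^{(n)}(V)$. The functor $J$ fibres over the constant functor $M$, with fibre $O(\R^d\oplus-)$ up to equivalence. Now apply Lemma \ref{lem:O}.

Let $k\ge2$. The fibres of $J_S\to C_S$ are products indexed by $S$, so they form a cartesian cube. We may therefore replace $J_S$ by $C_S$ in \eqref{eq:layer}. All the constructions below are natural in $(Q,U)$.

\smallskip
\noindent\emph{Step 1: an auxiliary variable.}
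For an inner product space $W$, define $C_S(W)$ like $C_S$, with $M$ replaced by $M\times W$ and $A$ by $A\times\{0\}$. Put $\cZ(W)=\tfib_S\ul{C_S(W)}$ and
\[
\Lambda(W)=\nabla\,\Gamma_c(Q\times Y'/\Sigma_k;\cZ(W)),\qquad\widetilde\Lambda(W)=\nabla\,\Gamma_c(Q\times Y';\cZ(W)).
\]
These are orthogonal functors of $W$, and $\Lambda(0)\simeq\Lambda_k$. We will compute with $\widetilde\Lambda$, where we may single out the $k$-th point, and return to $\Lambda$ in Step 4.

The space $Y'$ is the disjoint union, over the surjections $\beta:\ul k\to A$, of the subsets $Y_\beta\subset E^k$ on which $a_i=\beta(i)$. Fix $\beta$, and let $\pi:\widetilde M\to\operatorname{int}M$ be the fibration of paths starting at $a_k$. For $S\subset\ul{k-1}$, let $X_S(W)\to Q\times Y_\beta$ have fibres
\[
\big(\widetilde M\times W\times U_q\big)\ \setminus\ \bigcup_{i\in S}\pi^{-1}(a_i)\times\{0\}\times\{w_i-w_k\}.
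\]
These are pointed by the constant path and the origin. They are $(d+\dim W-2)$-connected by general position.

By the Fadell--Neuwirth fibration, the fibre of $\ul{C_{S\cup\{k\}}(W)}\to\ul{C_S(W)}$ has as stalk the complement of $\{x_i\}_{i\in S}$ in the leaf of $x_k$. The sheaf $\ul{X_S(W)}$ is the fibre of the inclusion of this complement into the leaf. The leaf does not depend on $S$, and $k\ge2$, so
\[
\cZ(W)\simeq\tfib_{S\subset\ul{k-1}}\ul{X_S(W)}\qquad\text{on }Q\times Y_\beta .
\]

\smallskip
\noindent\emph{Step 2: the derivatives in $W$.}
Define a sheaf of spectra on $Q\times E^m$ by
\[
\sigma^m=\operatorname{cofib}\Big(\Sigma^\infty_+\ul{\{(q,z,u):u\in U_q^m,\ u\ne z\}}\longrightarrow\s\Big).
\]
Its stalk at $(q,z)$ is $\s^{mU_q}$ if $z\in U_q^m$, and is zero otherwise. It is invariant under the action of $GL_m(\R)$ on $E^m$. It is also the smash product of the $m$ pullbacks of $\sigma=\sigma^1$.

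The space $\widetilde M\times W\times U_q$ is contractible, and the subsets removed from it are closed and disjoint. Excision therefore gives
\[
\Sigma^\infty\ul{X_S(W)}\simeq\bigoplus_{i\in S}\Sigma^{-1}\,\s^W\wedge\mathbf T_i\wedge\sigma(w_i-w_k),\qquad\mathbf T_i=\s^{T_{a_i}M}\wedge\pi^{-1}(a_i)_+,
\]
and the maps of the cube are the projections.

Apply $\mathsf P_m$ to the sections of $\ul{X_S(W)}$, sheafify, and take the total fibre over $S$. This produces a tower under $\cZ(W)$. Expanding the smash power, we find that its $m$-th layer is $\Omega^\infty\big((\s^{mW}\wedge\partial_m\wedge\mathcal D_m)_{h\Sigma_m}\big)$, where
\begin{equation}\label{eq:D}
\mathcal D_m=\bigoplus_{\alpha:\,\ul m\twoheadrightarrow\ul{k-1}}\Sigma^{-m}\,\mathbf T_\alpha\wedge\sigma_\alpha,\qquad\mathbf T_\alpha=\bigwedge_{j=1}^m\mathbf T_{\alpha(j)},\qquad\sigma_\alpha=\sigma^m\big((w_{\alpha(j)}-w_k)_{j}\big).
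\end{equation}
The spectrum $\mathbf T_\alpha$ is $md$-connective. The fibre of the map from $\cZ(W)$ to the $m$-th stage has $\big((m+1)(d+\dim W-2)-k\big)$-connected stalks.

The $m$-th layer is homogeneous of degree $m$ in $W$. So (O3) and Lemma \ref{lem:weiss} have two consequences:
\begin{itemize}
\item[(a)] We have $T_0\cZ\simeq*$, and the stalks of the fibre of $\cZ(0)\to T_m\cZ(0)$ are $((m+1)(d-2)-k)$-connected.
\item[(b)] We have $\Theta\widetilde\Lambda^{(m)}\simeq O(m)_+\wedge_{\Sigma_m}\big(\partial_m\wedge\nabla\,\Gamma_c(Q\times Y';\mathcal D_m)\big)$.
\end{itemize}

\smallskip
\noindent\emph{Step 3: sections of $\sigma_\alpha$.}
We claim that
\begin{equation}\label{eq:claim}
\nabla\,\Gamma_c(Q\times Y_\beta;\sigma_\alpha)\text{ is }(nv-e-k+r)\text{-connective, and is zero if }m<n+r-1.
\end{equation}

First consider the projection $\mathrm{pr}:Q\times E\to Q$. Over $\{z\ne0\}$, the section $u=0$ gives a nullhomotopy of $\s\to\sigma$. This produces a map to $\sigma$ from the constant sheaf $\s$ on $Q\times\{0\}$, and hence a map
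\begin{equation}\label{eq:thom}
\s\longrightarrow\mathrm{pr}_!\,\sigma,
\end{equation}
natural in $(Q,U)$. Over $q\in Q$, the sheaf $\sigma$ is supported on $U_q$, where it is constant with value $\s^{U_q}$. The stalk of \eqref{eq:thom} is the map $\s\to\Gamma_c(U_q;\s^{U_q})=\Omega^{U_q}\s^{U_q}$ adjoint to $z\mapsto-z$. So \eqref{eq:thom} is an equivalence.

Now $\sigma_\alpha$ is defined on all of $Q\times E^k$. Let $\lambda$ be a partition of $\ul k$ that refines the partition into fibres of $\beta$. It has $l\ge r$ blocks. Let $E^\lambda\subset E^k$ be the corresponding closed diagonal. As coordinates on $E^\lambda$ take $w_k$ and the differences $z_1,\dots,z_{l-1}$ between the other blocks and $w_k$.

Since $\alpha$ is surjective, the map $z\mapsto(w_{\alpha(j)}-w_k)_j$ is induced by a linear injection $\R^{l-1}\to\R^m$. By $GL_m(\R)$-invariance,
\[
\sigma_\alpha|_{Q\times E^\lambda}\simeq\sigma(z_1)\wedge\dots\wedge\sigma(z_{l-1})\wedge\s^{(m-l+1)U}.
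\]
Push forward along each $z_i$ using \eqref{eq:thom}, and then along $w_k$. This gives
\[
\nabla\,\Gamma_c(Q\times E^\lambda;\sigma_\alpha)\simeq\Sigma^{-e}\,\nabla\,\Gamma\big(Q;\s^{(m-l+1)U}\big).
\]
By \eqref{eq:nabla} and (O3), this spectrum vanishes if $m-l+1<n$, and it is always $(nv-e)$-connective.

Let $Y^\lambda\subset E^\lambda$ be the complement of the $E^\mu$, where $\mu$ runs through the strictly coarser partitions of the same kind. Then $Y^\lambda$ is open in $E^\lambda$, and its complement is stratified by the $Y^\mu$, each with fewer than $l$ blocks. By the localisation sequences for $\Gamma_c$ and induction on $l$, the spectrum $\nabla\,\Gamma_c(Q\times Y^\lambda;\sigma_\alpha)$ is $(nv-e-l+r)$-connective, and it vanishes if $m-r+1<n$. For the discrete partition we have $Y^\lambda=Y_\beta$, and this is \eqref{eq:claim}.

\smallskip
\noindent\emph{Step 4: conclusion.}
By (b), \eqref{eq:D} and \eqref{eq:claim}, the spectrum $\Theta\widetilde\Lambda^{(m)}$ vanishes unless $m\ge k-1$ and $m\ge n+r-1$. In that case it has no homotopy below degree
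\[
(1-m)+m(d-1)+(nv-e-k+r)\ \ge\ m(d-3)+r+nv-e\ \ge\ c+1-e.
\]

The functors $T_m$ and $\Theta(-)^{(m)}$ are formed from finite limits and sequential colimits. So they make sense for sheaves, and they commute with pullback, with $\Gamma_c$ and with $\nabla$. In particular, $\Theta\Lambda^{(m)}$ and $\Theta\widetilde\Lambda^{(m)}$ are obtained by applying $\nabla\,\Gamma_c$ to the sheaf of spectra $\cG=\Theta\cZ^{(m)}$ on $Q\times Y'/\Sigma_k$ and to its pullback along the covering $\kappa:Q\times Y'\to Q\times Y'/\Sigma_k$, respectively.

The map $(\kappa_!\kappa^*\cG)_{h\Sigma_k}\to\cG$ is an equivalence on stalks, and $\nabla\,\Gamma_c$ preserves colimits. Hence
\[
\Theta\Lambda^{(m)}\simeq\big(\Theta\widetilde\Lambda^{(m)}\big)_{h\Sigma_k}
\]
is $(c+1-e)$-connective as well. By (a) we have $T_0\Lambda\simeq*$, so every $T_m\Lambda(0)$ is $(c-e)$-connected by (O2). Again by (a), the connectivity of the fibre of $\Lambda(0)\to T_m\Lambda(0)$ tends to infinity with $m$. So $\Lambda_k\simeq\Lambda(0)$ is $(c-e)$-connected.
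\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
By Lemma \ref{lem:conv}, the space $\cG_k$ is $(c-e)$-connected for large $k$. By Lemma \ref{lem:layers} and the fibre sequences $\cG_k\to\cG_{k-1}\to\Lambda_k$, so is $\cG_0$. Now apply Lemma \ref{lem:alex}.
\end{proof}

\section{Proof of Theorems \ref{A} and \ref{B}}\label{sec:proof}

Let $d\ge5$, and write $c_n(v)$ for the number \eqref{eq:c}. We first recover the low degrees that are missing from Proposition \ref{prop:main}, and then pass from $0$-handles to general submanifolds.

\subsection{Low degrees}

\begin{lem}\label{lem:first}
Theorem \ref{B} holds for $n=1$.
\end{lem}

\begin{proof}
Put $X=F(P_1,\dots,P_r;M)$. It is the total fibre of the $(r-1)$-cube of the functors $F(P_1;M-\bigcup_{i\in S}P_i)$. By (B2), the space $\Omega^{v+1}X^{(1)}(V)$ is the loop space of the total fibre of the cube in (D1), for the manifolds multiplied by $D^v$. This multiplication does not change the numbers $d-p_i-2$. Hence $\pi_iX^{(1)}(V)=0$ for $v<i\le c_1(v)$.

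It remains to see that $X^{(1)}(V)$ is $v$-connected. For $r=1$ this is part of (B2). For $r\ge2$, it is the fibre of
\[
F(P_1,\dots,P_{r-1};M-P_r)^{(1)}(V)\longrightarrow F(P_1,\dots,P_{r-1};M)^{(1)}(V).
\]
Both spaces are $v$-connected by induction. The map is onto on $\pi_{v+1}$, because the cube in (D1) is at least $2$-cartesian.
\end{proof}

\begin{lem}\label{lem:points}
Theorem \ref{B} holds if each $P_i$ is a $0$-handle.
\end{lem}

\begin{proof}
Put $X=F(P_1,\dots,P_r;M)$. We argue by induction on $n$, for all $V$ at once, starting from Lemma \ref{lem:first}. Assume the statement for $n$. Since $c_n(v+1)=c_n(v)+n$, the sequence (O1) shows that $X^{(n+1)}(V)$ is $(c_n(v)-1)$-connected. By Proposition \ref{prop:main}, its homotopy groups also vanish in degrees $v+n+1<i\le c_{n+1}(v)$. We are therefore done if
\[
c_n(v)=n(d+v-3)+(r-1)(d-2)\ \ge\ v+n+2.
\]
For $d\ge5$, this fails only when $d=5$ and $n=r=1$.

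In that case $X^{(2)}(V)$ is $(v+1)$-connected. By (B2), the space $\Omega^{v+1}X^{(2)}(V)$ is the loop space of the fibre of the stabilisation map for $P_1\times D^v\subset M\times D^v$. That fibre is $(2d+v-6)$-connected by (D2). So $X^{(2)}(V)$ is $2(d+v-3)$-connected, as required.
\end{proof}

\subsection{Handle induction}
The functor $F(P_1,\dots,P_r;M)$ is symmetric in the $P_i$. It is trivial if one of them is a collar, because $B_{(-)}$ sends isotopy equivalences to equivalences. If $P_1=P'\cup H$ is obtained from $P'$ by attaching a handle $H$, then composing maps of cubes gives a fibre sequence
\begin{equation}\label{eq:add}
F(H,P_2,\dots;M-P')\longrightarrow F(P_1,P_2,\dots;M)\longrightarrow F(P',P_2,\dots;M).
\end{equation}

Next, let $H$ be a handle of index $j\ge1$ attached to $\partial M$. Cut it along two parallel hyperplanes as $H=H_-\cup H_0\cup H_+$. Then $H_0$ is a $(j-1)$-handle in $M$, the $H_\pm$ are $j$-handles in $M-H_0$, and the unions $H_0\cup H_\pm$ are collars. Two applications of \eqref{eq:add} give
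\begin{align*}
F(H_+,P_2,\dots;M-H_0-H_-)&\simeq F(H,P_2,\dots;M),\\
F(H_+,P_2,\dots;M-H_0)&\simeq\Omega F(H_0,P_2,\dots;M).
\end{align*}
By the definition of a total fibre, there is thus a fibre sequence
\begin{equation}\label{eq:cut}
F(H_+,H_-,P_2,\dots;M-H_0)\longrightarrow F(H,P_2,\dots;M)\longrightarrow\Omega F(H_0,P_2,\dots;M).
\end{equation}
These two sequences exist for handles of any index, and they induce fibre sequences on derivatives.

\begin{proof}[Proof of Theorem \ref{B}]
Fix $d$, $n$, $V$ and an integer $t$. We show, by downward induction on $r$ and for all $M$, that the $n$-th derivative at $V$ is $\min(c,t)$-connected. By Lemma \ref{lem:first} and repeated use of (O1), it is at least $\big(r-1-\binom n2\big)$-connected. So the claim holds for large $r$.

Assume the claim for $r+1$. By \eqref{eq:add} and induction on the number of handles, we may suppose that each $P_i$ is a single handle. We now induct on $\sum_ip_i$. If this sum is zero, apply Lemma \ref{lem:points}. Otherwise we may suppose that $p_1\ge1$, and apply \eqref{eq:cut} to $H=P_1$.

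The left-hand term involves $r+1$ submanifolds, and its number \eqref{eq:c} is $c+(d-p_1-2)\ge c$. For the right-hand term, the number \eqref{eq:c} is $c+1$ before looping. Running the induction for all $t$ in a fixed bounded range and all $r$ above a common threshold, or equivalently using the claim with $t+1$ in place of $t$ for this term, we find that both outer terms are $\min(c,t)$-connected. To be precise, one proves the bound $\min\big(c,\ t+\sum_{i=1}^r(d-3-p_i)-r(d-3)\big)$ at a fixed $r$ from the bound $\min(c,t)$ for $r+1$; this rises by one when $p_1$ drops by one, and is at least $\min(c,t-r(d-3))$.

The loss $r(d-3)$ must not be allowed to accumulate as $r$ decreases, so we organise the induction with the bound
\[
b=\min\Big(c,\ t-\sum_{i=1}^rp_i+r(d-3)\Big)
\]
for an arbitrary integer $t$, and check the three requirements directly.

\emph{Compatibility with \eqref{eq:add} and \eqref{eq:cut}.} Both entries of $b$ rise by one when some $p_i$ drops by one. Neither entry decreases when a further submanifold of handle dimension at most $d-3$ is added. So the outer terms of \eqref{eq:cut} are $b$-connected by the two inductive hypotheses, and so is the middle term.

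\emph{Start of the induction.} The second entry of $b$ equals $t-r+\sum_i(d-p_i-2)$. By Lemma \ref{lem:first} and (O1), the $n$-th derivative is at least $\big(\sum_i(d-p_i-2)-1-\binom n2\big)$-connected. This is at least $b$ once $r\ge t+1+\binom n2$.

\emph{Conclusion.} The derivative is therefore $b$-connected for every $r$ and $t$. For given $P_1,\dots,P_r$ and large $t$, we have $b=c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Theorem \ref{B} with $r=1$ says that $F^{(n)}(V)$ is $(nv+n(d-3)-p)$-connected. Hence $\Theta F^{(n)}$ is $(n(d-3)-p)$-connected, and in particular every $\cW_n$ is connected. The fibre of $\Phi_n$ is the fibre of $F(0)\to T_nF(0)$, which is $((n+1)(d-3)-p)$-connected by Lemma \ref{lem:weiss}(ii).
\end{proof}

\section{Proof of Theorem \ref{C}}\label{sec:opt}

Fix $n\ge1$. In the situation of Theorem \ref{B}, put
\[
G(P_1,\dots,P_r;M)=\pi_{c+1}F(P_1,\dots,P_r;M)^{(n)}(V).
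\]
By (O1) and Theorem \ref{B} for $n+1$, this group does not depend on $V$. It is the homotopy group of the $n$-th derivative spectrum in degree $c+1-nv$. We write $*$ for a $0$-handle. We will show that the relevant group is non-zero by mapping it onto one that is detected by a graph complex.

\subsection{Reduction to two points in a disc}

\begin{lem}\label{lem:shift}
If $H$ is a handle of index $1\le j\le d-3$, there is a surjection
\[
G(H,P_2,\dots;M)\longrightarrow G(H_0,P_2,\dots;M).
\]
There is also a surjection $G(*;M)\to G(*;M\times D^1)$.
\end{lem}

\begin{proof}
The $n$-th derivative of the left-hand term of \eqref{eq:cut} is $c$-connected by Theorem \ref{B}. This gives the first claim. By (B1), we have $\Omega F(P\times D^1;M\times D^1)(V)\simeq\Omega^2F(P;M)(\R\oplus V)$, naturally in $V$. So $G(*;M)\cong G(*\times D^1;M\times D^1)$, and the first claim applies to the $1$-handle $*\times D^1$.
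\end{proof}

\begin{lem}\label{lem:circle}
There is a surjection $G(*;S^1\times D^{d-1})\to G(*,*;D^d)$.
\end{lem}

\begin{proof}
Put $c=n(d+v-3)$, so that $c>e$. Let $H\subset D^d$ be the standard $(d-2)$-handle, and put $M=D^d-H\cong S^1\times D^{d-1}$. In the fibre sequence
\[
F(*,H;D^d)\longrightarrow F(*;M)\longrightarrow F(*;D^d),
\]
the second map has a section up to equivalence, given by a disc in $M$ around $*$. So $\pi_{c+1}F(*,H;D^d)^{(n)}(V)$ is a direct summand of $G(*;M)$. By \eqref{eq:cut}, this summand maps onto $G(*,H_0;D^d)$, provided that
\begin{equation}\label{eq:codim2}
\pi_c\,F(*,H_+,H_-;D^d-H_0)^{(n)}(V)=0.
\end{equation}
Since $H_0$ has index $d-3$, Lemma \ref{lem:shift} then finishes the proof.

The functor in \eqref{eq:codim2} is the total fibre of the functors $F(*;M')$, where $M'$ runs through the square with vertices
\[
M\simeq S^1,\qquad D^d-H_0-H_\pm\simeq*,\qquad D^d-H_0\simeq S^2.
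\]
This square is a homotopy pushout. The proof of Proposition \ref{prop:main} is natural in $M'$, so we may apply it to the total fibre of the square. The term $\Lambda_1$ does not depend on $M'$, so its total fibre is trivial. For $k\ge2$, the manifold $M'$ enters the final estimate only through the $md$-connectivity of $\mathbf T_\alpha=\s^{md}\wedge(\Omega M')^m_+$.

It thus suffices to show that the square of spectra $\Sigma^\infty_+(\Omega M')^m$ has $0$-connective total fibre. Its total cofibre is the suspension spectrum of the cofibre of a map from the unreduced suspension of $(\Omega S^1)^m$ to $(\Omega S^2)^m$. Both spaces are connected. The map is onto on $\pi_1$, because the pushout square induces an isomorphism $\pi_1S^1\to\pi_2S^2$. So the total cofibre is $2$-connective, and the total fibre is $0$-connective.
\end{proof}

\subsection{A class from the hairy graph complex}
We use a theorem of Songhafouo Tsopm\'en\'e and Turchin \cite[Theorem 0.2 and Section 2]{ST}, which extends \cite{AT}. For $D>2v+1$, it identifies the rational homotopy of the space of string links $\R^v\sqcup\R^v\hookrightarrow\R^D$, modulo immersions, with the homology of a graph complex.

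The complex is spanned by connected graphs with at least one univalent vertex, called a hair, and with all other vertices at least trivalent. Hairs are coloured by the two components. An edge has degree $D-1$, an internal vertex has degree $-D$, and a hair has degree $-v$. The differential splits vertices. For $D$ and $v$ odd, the homology classes of unitrivalent graphs form the space of coloured unitrivalent diagrams modulo the AS and IHX relations.

\begin{lem}\label{lem:graph}
For all sufficiently large even $d$, the group $G(*,*;D^d)$ surjects onto $\Z$.
\end{lem}

\begin{proof}
Choose an odd number $v>n^2+n+1$, and let $d\ge nv+n^2+2$ be even. Put $X=F(*,*;D^d)$, so that
\[
c+1=(n+1)(d-2)+n(v-1)+1.
\]
Let $0\le u\le n$. By (B1) and isotopy extension, in degrees $i>v+u$ the group $\pi_iX(\R^{v+u})$ is $\pi_{i-v-u}$ of the total fibre of the square of spaces of framed $(v+u)$-dimensional string links in $\R^{d+v+u}$, with two, one or no components. Framings and immersions are products over the components, so they do not affect this total fibre. The square splits on homotopy groups, so rationally these groups are computed by the graphs that use both colours. They are finitely generated, by the convergence of embedding calculus \cite{GW}.

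Consider such a graph with $g$ loops and $l\ge2$ hairs, and put $m=g+l-1$. It has $m+g-1-\delta$ internal vertices, where $0\le\delta\le2m-2$, and $\delta=0$ exactly when it is unitrivalent. Counting edges shows that it contributes to $\pi_iX(\R^{v+u})$ for
\[
i=m(d-2)+g(v+u-1)+1+\delta.
\]

Take $u=0$, and consider a chain of $n$ bubbles ending in two hairs of different colours. It has degree $c+1$. It is non-zero modulo AS and IHX, since the $\mathfrak{sl}_2$ weight system \cite{BN} sends it to a non-zero multiple of the Casimir tensor. So $\pi_{c+1}X(\R^v)$ is infinite.

Now let $1\le u\le n$. We claim that no graph has degree $i$ with $c+1\le i\le c+nu$. There are three cases.
\begin{itemize}
\item If $m\ge n+2$, then $i\ge c+1+(d-2)-n(v-1)>c+n^2$.
\item If $m\le n+1$ and $g\le n-1$, then $i\le c+1-(v-1)+n^2+n<c+1$.
\item Otherwise $g=n$ and $m=n+1$, since $g\le m-1$. Then $i\ge c+1+nu$.
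\end{itemize}
By \eqref{eq:built}, the group $\pi_{c+1}\tau_{n-1}X(\R^v)$ is therefore finite. By (O2), the image of $G(*,*;D^d)$ in $\pi_{c+1}X(\R^v)$ has finite index. It is thus an infinite finitely generated abelian group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
We prove the statement for $\Phi_{n-1}$, where $n\ge1$. For a large even number $d'\ge d$, Lemmas \ref{lem:shift}, \ref{lem:circle} and \ref{lem:graph} give surjections
\[
G(P;S^1\times D^{d-1})\to G(*;S^1\times D^{d-1})\to G(*;S^1\times D^{d'-1})\to G(*,*;D^{d'})\to\Z .
\]
So the group $G=\pi_b\Theta F^{(n)}$, where $b=n(d-3)+1-p$, has $G/2G\ne0$. An involution on a non-zero $\mathbb F_2$-vector space has non-zero coinvariants. Hence
\[
\pi_b\big(\Theta F^{(n)}_{hO(n)}\big)\cong G_{\pi_0O(n)}\ne0.
\]
In the fibre sequence
\[
\fib\Phi_n\longrightarrow\fib\Phi_{n-1}\longrightarrow\Omega^\infty\big(\Theta F^{(n)}_{hO(n)}\big),
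\]
the left-hand term is $b$-connected by Theorem \ref{A}. So $\pi_b\fib\Phi_{n-1}\ne0$, and $\Phi_{n-1}$ is not $(b+1)$-connected.
\end{proof}

\begin{thebibliography}{GKW01}

\bibitem[Aro02]{Aro02} G. Arone, \emph{The Weiss derivatives of $BO(-)$ and $BU(-)$}, Topology 41 (2002), 451--481.

\bibitem[Aro09]{Aro09} G. Arone, \emph{Derivatives of embedding functors I: the stable case}, J. Topol. 2 (2009), 461--516.

\bibitem[AT15]{AT} G. Arone and V. Turchin, \emph{Graph-complexes computing the rational homotopy of high dimensional analogues of spaces of long knots}, Ann. Inst. Fourier 65 (2015), 1--62.

\bibitem[BN95]{BN} D. Bar-Natan, \emph{On the Vassiliev knot invariants}, Topology 34 (1995), 423--472.

\bibitem[BLR75]{BLR} D. Burghelea, R. Lashof and M. Rothenberg, \emph{Groups of automorphisms of manifolds}, Lecture Notes in Math. 473, Springer, 1975.

\bibitem[Cra87]{Cra} M. C. Crabb, \emph{$U(n)$ and $\Omega U(n)$}, in Homotopy theory (Durham, 1985), London Math. Soc. Lecture Note Ser. 117, 1987.

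\bibitem[Goo90]{Goo90} T. Goodwillie, \emph{A multiple disjunction lemma for smooth concordance embeddings}, Mem. Amer. Math. Soc. 86 (1990), no. 431.

\bibitem[Goo03]{Goo03} T. Goodwillie, \emph{Calculus III: Taylor series}, Geom. Topol. 7 (2003), 645--711.

\bibitem[GK15]{GK} T. Goodwillie and J. Klein, \emph{Multiple disjunction for spaces of smooth embeddings}, J. Topol. 8 (2015), 651--674.

\bibitem[GKW01]{GKW} T. Goodwillie, J. Klein and M. Weiss, \emph{Spaces of smooth embeddings, disjunction and surgery}, in Surveys on surgery theory, Vol. 2, Ann. of Math. Stud. 149, 2001, 221--284.

\bibitem[GKK23]{GKK} T. Goodwillie, M. Krannich and A. Kupers, \emph{Stability of concordance embeddings}, Proc. Roy. Soc. Edinburgh Sect. A (2023), arXiv:2207.13216.

\bibitem[GW99]{GW} T. Goodwillie and M. Weiss, \emph{Embeddings from the point of view of immersion theory II}, Geom. Topol. 3 (1999), 103--118.

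\bibitem[Joh95]{Joh} B. Johnson, \emph{The derivatives of homotopy theory}, Trans. Amer. Math. Soc. 347 (1995), 1295--1321.

\bibitem[KRW26]{KRW} M. Krannich and O. Randal-Williams, \emph{Diffeomorphisms of discs and the second Weiss derivative of $B\mathrm{Top}(-)$}, Invent. Math. (2026), arXiv:2109.03500.

\bibitem[LM26]{LM} J. Lobo Fernandes and S. Mu\~noz-Ech\'aniz, \emph{Diffeomorphism groups of solid tori and the rational pseudoisotopy stable range}, arXiv:2602.08140.

\bibitem[Lur09]{Lur} J. Lurie, \emph{Higher topos theory}, Ann. of Math. Stud. 170, 2009.

\bibitem[Mil85]{Mil} H. Miller, \emph{Stable splittings of Stiefel manifolds}, Topology 24 (1985), 411--419.

\bibitem[ME23]{ME} S. Mu\~noz-Ech\'aniz, \emph{A Weiss--Williams theorem for spaces of embeddings and the homotopy type of spaces of long knots}, arXiv:2311.05541.

\bibitem[RW22]{RW} O. Randal-Williams, \emph{Diffeomorphisms of discs}, Proc. Int. Cong. Math. 2022, Vol. 4, 2856--2878.

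\bibitem[ST18]{ST} P. A. Songhafouo Tsopm\'en\'e and V. Turchin, \emph{Rational homology and homotopy of high dimensional string links}, Forum Math. 30 (2018), arXiv:1504.00896.

\bibitem[Wei95]{Wei95} M. Weiss, \emph{Orthogonal calculus}, Trans. Amer. Math. Soc. 347 (1995), 3743--3796.

\bibitem[Wei98]{Wei98} M. Weiss, \emph{Erratum to ``Orthogonal calculus''}, Trans. Amer. Math. Soc. 350 (1998), 851--855.

\bibitem[Wei99]{Wei99} M. Weiss, \emph{Embeddings from the point of view of immersion theory I}, Geom. Topol. 3 (1999), 67--101.

\bibitem[WW88]{WW} M. Weiss and B. Williams, \emph{Automorphisms of manifolds and algebraic $K$-theory: I}, $K$-Theory 1 (1988), 575--626.

\end{thebibliography}

\end{document}
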